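\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
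\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\inn}{inn}
\DeclareMathOperator{\chr}{char}

\title{Groups of Hodge type and fundamental groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Simpson proved that a rigid representation of a K\"ahler group has real Zariski closure of Hodge type, so that $\SL_n(\ZZ)$ is not a K\"ahler group for $n\geq 3$. We prove an analogue for \'etale fundamental groups in characteristic $p$. In particular, if $n\geq 3$ and $p\geq n+2$, then no finite-index subgroup of $\SL_n(\ZZ)$ has the same prime-to-$p$ completion as the fundamental group of a smooth variety over $\Fpb$. The bound on $p$ is optimal. The same holds, for large $p$, for every higher rank arithmetic group that is not of Hodge type. Conversely, for arithmetic groups of type $A$, and for most groups of types $B$, $C$, $D$ and $E_7$ over number fields other than $\QQ$, we show that Hodge type is the only obstruction.
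\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth variety over an algebraically closed field of characteristic $p$, and let $\pi_1(X)^{(p')}$ be the largest quotient of its \'etale fundamental group of order prime to $p$. If $X$ is proper and lifts to characteristic zero, then $\pi_1(X)^{(p')}$ is the prime-to-$p$ completion $\Gamma^{(p')}$ of the topological fundamental group $\Gamma$ of the lift. One would like to know, with no lifting hypothesis, for which finitely generated groups $\Gamma$ there is an isomorphism
\[
\Gamma^{(p')}\cong \pi_1(X)^{(p')}.
\]

Over $\CC$, a basic restriction on fundamental groups comes from non-abelian Hodge theory. A connected semisimple real algebraic group is of \emph{Hodge type} if it has a compact maximal torus. Simpson showed that a rigid representation of the fundamental group of a compact K\"ahler manifold underlies a complex variation of Hodge structure, and hence that its real Zariski closure is of Hodge type (\cite[\S 4]{simpson}; see \cite{mochizuki} for the quasi-projective theory). This excludes rigid lattices in $\SL_n(\RR)$ for $n\geq 3$, in $\Spin(a,b)$ for $a$ and $b$ odd, in the split form of $E_6$, and in complex groups. The obstruction lives at the real place, and its proof uses harmonic metrics. In characteristic $p$ we have no such metrics, and the fundamental group is only a profinite group.

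We show that the obstruction nonetheless persists. Call a smooth proper compactification \emph{good} if its boundary is a (possibly empty) strict normal crossings divisor. The simplest case of our results is the following.

\begin{thm}[See Corollary \ref{latticecor}]\label{slnintro}
Let $n\geq 3$, let $\Gamma\subset \SL_n(\ZZ)$ be a subgroup of finite index, and let $p$ be a prime.
\begin{enumerate}
\item Suppose $p\geq n+2$. Let $X$ be a smooth variety over $\Fpb$, or a smooth variety with a good compactification over any algebraically closed field of characteristic $p$ or $0$. Then $\pi_1(X)^{(p')}$ is not isomorphic to $\Gamma^{(p')}$.
\item For any $p$ and any finite set of primes $S$, the closure of $\Gamma$ in $\prod_{\ell\notin S}\SL_n(\ZZ_\ell)$ is not the fundamental group of a smooth variety over $\Fpb$.
\end{enumerate}
\end{thm}

\begin{rmk}
\begin{enumerate}
\item The bound in (1) cannot be improved. If $p\leq n+1$, then $\SL_n(\ZZ)^{(p')}$ is trivial (Remark \ref{sharp}).
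\item The restrictions previously known in characteristic $p$ include finite presentation of the tame fundamental group (\cite{ess}), constraints on unipotent completions coming from weights (\cite{pridham}), and the integrality properties coming from companions (\cite{eg}, \cite{dje}). None of them excludes $\SL_n(\ZZ)$, which is finitely presented, has trivial unipotent completion, and has only integral representations. We know of no earlier result that does.
\item It is essential to use infinitely many primes $\ell$. For $n\geq 4$ and any fixed $\ell$, an open subgroup of $\SL_n(\ZZ_\ell)$ is the image of a rigid representation of the fundamental group of a unitary Shimura variety: use signature $(2,n-2)$ and an imaginary quadratic field in which $\ell$ splits.
\end{enumerate}
\end{rmk}

Our main theorem is a counterpart of Simpson's for arbitrary finitely generated groups. For a representation $\rho$ we write $\ad\rho$ for its trace-zero endomorphisms, and we call $\rho$ \emph{cohomologically rigid} if $H^1(\Gamma,\ad\rho)=0$.

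\begin{thm}[See Theorem \ref{rigidthm}]\label{rigidintro}
Let $\Gamma$ be a finitely generated group and let $n\geq 2$. The following holds for all but finitely many primes $p$. Suppose $\Gamma^{(p')}\cong\pi_1(X)^{(p')}$ for a smooth proper variety $X$ over an algebraically closed field of characteristic $p$ or $0$. Let $\rho\colon\Gamma\to\SL_n(\CC)$ be irreducible and cohomologically rigid. Then $\rho$ preserves a non-degenerate Hermitian form. If the complex Zariski closure of $\rho(\Gamma)$ is connected, then its real Zariski closure is of Hodge type.
\end{thm}

This excludes, for example, the fundamental groups of closed orientable hyperbolic $3$-manifolds (Corollary \ref{examples}). For higher rank arithmetic groups we do not need $X$ to be proper, and we can often prove a converse.

\begin{thm}[See Corollary \ref{latticecor} and Theorem \ref{classification}]\label{classintro}
Let $G$ be an absolutely almost simple, simply connected group over a number field $F$, such that $G(F\otimes\RR)$ has real rank at least $2$. Let $\Gamma\subset G(F)$ be an arithmetic subgroup. Consider the following conditions.
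\begin{enumerate}
\item $G(F\otimes\RR)$ is of Hodge type.
\item Some finite-index subgroup $\Gamma_1\subset\Gamma$ has profinite completion isomorphic to the \'etale fundamental group of a smooth complex variety.
\item There is a finite-index subgroup $\Gamma_1\subset\Gamma$ such that, for all but finitely many $p$, we have $\Gamma_1^{(p')}\cong\pi_1(X)^{(p')}$ for some smooth variety $X$ over $\Fpb$.
\item For infinitely many $p$, there are a finite-index subgroup $\Gamma_1\subset\Gamma$ and a smooth variety $X$ over $\Fpb$ with $\Gamma_1^{(p')}\cong\pi_1(X)^{(p')}$.
\end{enumerate}
Then $(2)\Rightarrow(3)\Rightarrow(4)\Rightarrow(1)$. The four conditions are equivalent in each of the following cases:
\begin{itemize}
\item $G$ is of type $A_m$;
\item $F\neq\QQ$, the group $G$ is of type $B_m$ or $C_m$ ($m\geq 2$), $D_m$ ($m\geq 5$) or $E_7$, and its congruence kernel is finite.
\end{itemize}
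\end{thm}

\begin{rmk}
\begin{enumerate}
\item The implication $(4)\Rightarrow(1)$ is the new one, and we prove it with an explicit bound on $p$.
\item For the converse we change the real forms of $G$ without changing its finite adelic points, a device used by Aka (\cite{aka}) to produce lattices with isomorphic profinite completions. It shows that ``Hodge type'' cannot be replaced by ``Hermitian type''. We do not obtain the converse for all $G$; see Remark \ref{limits}.
\end{enumerate}
\end{rmk}

Here is the idea of the proof, for $\Gamma=\SL_n(\ZZ)$. Choose a prime $\ell$ that is a primitive root modulo $p$. Then $\SL_n(\ZZ_\ell)$ has order prime to $p$, so the standard representation gives a local system on $X$. By rigidity it descends to a model of $X$ over a finite field, where it has $\ell'$-adic companions for all $\ell'\neq p$. Its Frobenius eigenvalues have absolute value $1$, so complex conjugation of the coefficients replaces the local system by its dual. Therefore, if the Frobenius element at $\ell'$ acts on the coefficients as complex conjugation, then the companion is conjugate self-dual: it takes values in a unitary group over $\QQ_{\ell'}$. If the companion factors through $\pi_1(X)^{(p')}$, we obtain a representation of $\SL_n(\ZZ)$ that contradicts Margulis superrigidity.

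Two points need care.
\begin{itemize}
\item The companion must have monodromy of order prime to $p$. This fails for the obvious choice of $\ell'$, which satisfies $\ell'\equiv -1\pmod p$. We instead take $\ell'$ whose Frobenius element is the \emph{product} of complex conjugation and the Frobenius element at $\ell$. Then $\ell'\equiv-\ell\pmod p$, and $|\SU_n(\FF_{\ell'})|\equiv\pm|\SL_n(\FF_\ell)|\pmod p$.
\item Passing to companions permutes the rigid representations of $\Gamma$ in a way that we cannot identify. This does no harm, because the permutation is surjective and every member of its image is conjugate self-dual.
\end{itemize}

The method of permuting a finite set of rigid local systems by taking companions, with tame specialization to pass between fibers, is due to Esnault and Groechenig (\cite{eg}). Klevdal and Patrikis combined it with Margulis superrigidity (\cite{kp}), and Krishnamoorthy and Lam used it to bound Frobenius trace fields (\cite{kl}). That purity constrains compatible systems at the real place is well known; see \cite{drinfeld} and \cite{hui}. Primes whose Frobenius element is complex conjugation were exploited, for another purpose, by Clozel (\cite{clozel}). We construct the conjugate self-dual companions and prove Theorem \ref{rigidintro} in \S\ref{abstractsec}, and we treat arithmetic groups in \S\ref{latticesec}.

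\subsection{Notation}
Varieties are connected, separated and of finite type. We omit base points. For a finite set of primes $P$ and a profinite group $\Pi$, we write $\Pi^{(P')}$ for the largest quotient of $\Pi$ whose order is prime to every element of $P$. For a discrete group $\Gamma$ we put $\Gamma^{(P')}=\widehat{\Gamma}^{(P')}$. Representations and cohomology of profinite groups are continuous.

We take $\Qb\subset\CC$ and write $c\in\Gal(\Qb/\QQ)$ for complex conjugation. If $r$ is a representation and $\sigma$ is an embedding or automorphism of its coefficient field, then $\sigma r$ is obtained by applying $\sigma$ to matrix entries. We write $\ol r=cr$, and $r^\vee$ for the dual. For an algebraic representation $r$ of the complexification of a real group $H$, the representation $\ol r$ is the algebraic representation that is complex conjugate to $r$ on $H(\RR)$.

\section{Abstract arguments: conjugate self-dual companions of rigid representations}\label{abstractsec}

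We first express the Hodge type condition in terms of representations.

\begin{lem}\label{hodgelem}
Let $H$ be a connected semisimple real algebraic group with Cartan involution $\theta$. Then $\ol r^{\,\vee}\cong r\circ\theta$ for every representation $r$ of $H_\CC$. Consequently, if $H$ is of Hodge type then $\ol r\cong r^\vee$ for all $r$. Conversely, if $\ol r\cong r^\vee$ for a collection of irreducible representations whose highest weights span the rational weight space, then $H$ is of Hodge type.
\end{lem}

\begin{proof}
The elements $g\in H(\CC)$ with $\ol g=\theta g$ form a compact Zariski-dense subgroup. For such $g$ we have $\operatorname{tr}\ol r(g)=\ol{\operatorname{tr}r(\theta g)}=\operatorname{tr}r^\vee(\theta g)$, which gives the first claim. The group $H$ has a compact maximal torus if and only if $\theta$ is inner, that is, if and only if $\theta$ induces the identity on the based root datum.
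\end{proof}

\begin{assumption}\label{setup}
Let $X$ be a smooth variety over an algebraically closed field $k$, and let $P$ be a finite, possibly empty, set of primes. We assume that one of the following holds:
\begin{enumerate}[(I)]
\item $k$ is the algebraic closure of a finite field;
\item $X$ has a good compactification, and $\chr k$ is $0$ or belongs to $P$.
\end{enumerate}
We put $\Pi=\pi_1(X)^{(P')}$.
\end{assumption}

\begin{defn}
A prime $\ell$ is \emph{$n$-admissible} if $\ell\neq\chr k$, $\ell\notin P$, and the order of $\ell$ in $\FF_p^\times$ is greater than $n$ for every $p\in P$.
\end{defn}

\begin{lem}\label{torsionlem}
Let $\ell$ be $n$-admissible, let $\ell'\notin P$ be a prime, and let $K\subset\GL_n(\Qb_{\ell'})$ be a compact subgroup. Suppose that for each $p\in P$ and each element of $K$ of order $p$, the set of eigenvalues is stable under $z\mapsto z^\ell$. Then $K$ has order prime to $P$. In particular, every compact subgroup of $\GL_n(\QQ_\ell)$ has order prime to $P$.
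\end{lem}

\begin{proof}
The group $K$ has an open pro-$\ell'$ subgroup, so its Sylow $p$-subgroups are finite. An element of order $p$ has a primitive $p$-th root of unity $\zeta$ as an eigenvalue. It then has all the $\zeta^{\ell^j}$ as eigenvalues, and there are more than $n$ of these. So there is no such element. For the last assertion take $\ell'=\ell$ and apply a Frobenius element of $\Gal(\Qb_\ell/\QQ_\ell)$ to the eigenvalues.
\end{proof}

For the next three statements, $X_0$ is a smooth geometrically connected variety over $\FF_q$, and $\ol X_0$ is its base change to $\ol\FF_q$. The primes $\ell$ and $\ell'$ do not divide $q$, and we are given embeddings $\iota\colon\Qb\to\Qb_\ell$ and $\iota'\colon\Qb\to\Qb_{\ell'}$. An $\ell$-adic and an $\ell'$-adic representation of $\pi_1(X_0)$ are \emph{companions} if, at each closed point, their characteristic polynomials of Frobenius are the images under $\iota$ and $\iota'$ of one polynomial over $\Qb$.

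\begin{thm}[Lafforgue, Deligne, Drinfeld]\label{companions}
Let $\tau\colon\pi_1(X_0)\to\GL_d(\Qb_\ell)$ be irreducible, with determinant of finite order.
\begin{enumerate}
\item The characteristic polynomials of all Frobenius elements have coefficients in a single number field, and all complex absolute values of their roots equal $1$.
\item There is a semisimple $\ell'$-adic companion $\tau'$ of $\tau$.
\item If $X_0$ has a good compactification and $\tau$ is tame, then $\tau'$ is tame.
\end{enumerate}
\end{thm}

Part (1) is proved in \cite[Chapitre VII]{lafforgue} and \cite{deligne:finitude}, and part (2) in \cite[Theorem 1.1 and \S 1.2]{drinfeld}. Part (3) follows, as in \cite{eg}, from \cite[Th\'eor\`eme 9.8]{deligne:constantes} and the curve criterion for tameness of \cite{ks}.

\begin{lem}\label{dimlem}
Let $V$ and $V'$ be companions, pure of weight $0$. Then $\dim V^U=\dim (V')^U$ for every open subgroup $U\subset\pi_1(\ol X_0)$. If $X_0$ is proper, then also $\dim H^1(\ol X_0,V)=\dim H^1(\ol X_0,V')$.
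\end{lem}

\begin{proof}
After enlarging $\FF_q$, the cover attached to $U$ descends to a geometrically connected cover $Y_0\to X_0$. Let $e=\dim X_0$. By \cite[3.3.4]{weil2}, the group $H^j_c(\ol Y_0,V^\vee)$ has weights at most $j$. For $j=2e$ it is dual to $V^U$ up to a Tate twist, and it is pure of weight $2e$. Thus $\dim V^U$ is the number of reciprocal poles of $L(Y_0,V^\vee,t)$ of absolute value $q^e$, counted with multiplicity. Companions have the same $L$-function, which proves the first claim. If $X_0$ is proper, then $H^j(\ol X_0,V)$ is pure of weight $j$ for every $j$, so its dimension can likewise be read off from $L(X_0,V,t)$.
\end{proof}

\begin{lem}\label{descentlem}
Let $\tau\colon\pi_1(\ol X_0)\to\GL_d(\QQ_\ell)$ be absolutely irreducible, and suppose that its isomorphism class has finite orbit under Frobenius. After a finite extension of $\FF_q$, it extends to a representation $\pi_1(X_0)\to\GL_d(\QQ_\ell)$ with determinant of finite order. If $\det\tau=1$, the extension can be chosen to have trivial determinant.
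\end{lem}

\begin{proof}
Enlarge $\FF_q$ so that $X_0$ has a rational point and Frobenius fixes the class of $\tau$. Then $\pi_1(X_0)=\pi_1(\ol X_0)\rtimes\Phi^{\widehat\ZZ}$, and there is $A\in\GL_d(\QQ_\ell)$ with $\tau(\Phi\gamma\Phi^{-1})=A\tau(\gamma)A^{-1}$ for all $\gamma\in\pi_1(\ol X_0)$. Replacing $\Phi$ by $\Phi^d$ and $A$ by $A^d/\det A$, we may assume $\det A=1$.

The $\ZZ_\ell$-span of the image of $\tau$ is a lattice in the matrix algebra, and conjugation by $A$ preserves it. So the image of $A$ in $\PGL_d(\QQ_\ell)$ lies in a compact subgroup. As $\det A=1$, the matrix $A$ lies in a compact subgroup of $\SL_d(\QQ_\ell)$. Hence $\Phi\mapsto A$ defines a continuous extension. Its determinant is trivial on $\Phi$, and has finite order on $\pi_1(\ol X_0)$ by \cite[1.3.4]{weil2}.
\end{proof}

We return to the situation of Assumption \ref{setup}. The following proposition is the main step.

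\begin{prop}\label{keyprop}
Let $\ell$ be $n$-admissible, and let $L\subset\Qb$ be a finite Galois extension of $\QQ$ in which $\ell$ splits completely. Let $\cR$ be one of the following sets, and assume that it is finite:
\begin{enumerate}[(a)]
\item the set of isomorphism classes of irreducible representations $\Pi\to\SL_n(\Qb_\ell)$;
\item when $X$ is proper, the subset consisting of those $\rho$ with $H^1(\Pi,\ad\rho)=0$.
\end{enumerate}
Let $\rho_1,\dots,\rho_m\in\cR$ and $a\geq 1$. Suppose that every irreducible constituent of $\rho_i^{\otimes b}$, for $1\leq b\leq a$, can be realized over $\QQ_\ell$.

Then there are a prime $\ell'\notin P$, an embedding $\iota'\colon\Qb\to\Qb_{\ell'}$, an element $\sigma\in\Gal(\Qb_{\ell'}/\QQ_{\ell'})$ with $\sigma\iota'=\iota'c$ on $L$, and irreducible representations $\rho_i'\colon\Pi\to\SL_n(\Qb_{\ell'})$, such that:
\begin{enumerate}
\item every irreducible constituent $\tau'$ of $(\rho_i')^{\otimes b}$, for $1\leq b\leq a$, satisfies $\sigma\tau'\cong(\tau')^\vee$;
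\item $\dim\Hom_U(\rho_i',\rho_j')=\dim\Hom_U(\rho_i,\rho_j)$ for all $i,j$ and all open subgroups $U\subset\Pi$;
\item in case (b), $H^1(\Pi,\ad\rho_i')=0$ for all $i$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: passage to a finite field.} We produce a smooth geometrically connected variety $X_0$ over a finite field $\FF_q$ with $\ell\nmid q$, and a surjection
\[
\mathrm{sp}\colon\pi_1(X)\twoheadrightarrow\Delta
\]
through which all the $\rho_i$ factor. Here $\Delta$ is $\pi_1(\ol X_0)$ in case (I), and its tame quotient in case (II).

In case (I), take a model $X_0$ of $X$ and let $\mathrm{sp}$ be the identity. In case (II), spread out $X$ and its good compactification over a regular finitely generated subring of $k$, and let $X_0$ be the fiber at a closed point. If $\chr k=0$, choose the closed point so that its residue characteristic is different from $\ell$ and does not divide the order of the image of any $\rho_i$. This excludes only finitely many primes. If $\chr k>0$, these conditions hold automatically, since $\chr k\in P$. The tame specialization map $\mathrm{sp}$ is surjective and induces an isomorphism on prime-to-$q$ quotients (\cite[Expos\'es X and XIII]{sga1}; see also \cite[Corollary A.12]{lo}). So the $\rho_i$ factor through it.

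Suppose that $X$ is proper. Let $V$ be a representation of $\Delta$ over $\Qb_{\ell'}$, for a prime $\ell'\notin P$ not dividing $q$ (possibly $\ell'=\ell$), whose image has order prime to $P$. Then
\begin{equation}\label{h1}
H^1(\Pi,V)\cong H^1(\pi_1(X),V)\cong H^1(X,V)\cong H^1(\ol X_0,V).
\end{equation}
For the first isomorphism, note that a cocycle defines a homomorphism $\pi_1(X)\to V\rtimes\GL(V)$ whose image is an extension of a group of order prime to $P$ by a pro-$\ell'$ group. The last isomorphism is smooth and proper base change.

\emph{Step 2: descent.} A Frobenius twist of $\rho_i\colon\Delta\to\SL_n(\Qb_\ell)$ has the same image as $\rho_i$. Its pullback along $\mathrm{sp}$ is therefore an irreducible representation of $\Pi$, and it lies in $\cR$; in case (b) this uses \eqref{h1}. Since $\cR$ is finite and $\mathrm{sp}$ is surjective, the class of $\rho_i$ has finite Frobenius orbit.

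Let $\mathcal T$ be the finite set of irreducible constituents of the $\rho_i^{\otimes b}$ with $1\leq b\leq a$. It contains the $\rho_i$, and its members also have finite Frobenius orbits. By Lemma \ref{descentlem}, after enlarging $\FF_q$ we may extend each $\tau\in\mathcal T$ to a representation of $\pi_1(X_0)$ over $\QQ_\ell$ with determinant of finite order, and with trivial determinant if $\tau$ is one of the $\rho_i$.

Fix $\iota\colon\Qb\to\Qb_\ell$. Let $E\subset\Qb$ be the field generated by the $\iota$-preimages of the coefficients of the characteristic polynomials of Frobenius on all $\tau$ and $\tau^\vee$ with $\tau\in\mathcal T$. By Theorem \ref{companions}(1), $E$ is a number field, and $c$ carries each such polynomial for $\tau$ to the corresponding polynomial for $\tau^\vee$. Thus $c(E)=E$. By construction $\iota(E)\subset\QQ_\ell$, and by hypothesis $\iota(L)\subset\QQ_\ell$.

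\emph{Step 3: the choice of $\ell'$.} Let $g\in\Gal(\Qb/\QQ)$ be induced, through $\iota$, by an arithmetic Frobenius element of $\Gal(\Qb_\ell/\QQ_\ell)$. Then $g$ fixes $E$ and $L$ pointwise, and it raises $p$-th roots of unity to the power $\ell$ for each $p\in P$. Hence $gc$ acts on $E$ and on $L$ as $c$, and it acts on $p$-th roots of unity by $\zeta\mapsto\zeta^{-\ell}$.

Let $\Omega$ be a finite Galois extension of $\QQ$ containing $E$, $L$ and these roots of unity. By the \v{C}ebotarev density theorem there are a prime $\ell'\notin P$, not dividing $q$ and unramified in $\Omega$, and an embedding $\iota'\colon\Qb\to\Qb_{\ell'}$, such that an arithmetic Frobenius element $\sigma\in\Gal(\Qb_{\ell'}/\QQ_{\ell'})$ satisfies
\[
\sigma\iota'=\iota'gc\quad\text{on }\Omega .
\]
For $\tau\in\mathcal T$, let $\tau'$ be its semisimple companion with respect to $\iota$ and $\iota'$. The representations $\sigma\tau'$ and $(\tau')^\vee$ are semisimple and have the same characteristic polynomials of Frobenius. Therefore
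\begin{equation}\label{selfdual}
\sigma\tau'\cong(\tau')^\vee .
\end{equation}

\emph{Step 4: return to $\Pi$.} Restrict the $\tau'$ to $\pi_1(\ol X_0)$. They remain semisimple, because this subgroup is normal. They factor through $\Delta$, by Theorem \ref{companions}(3) in case (II). The $\rho_i'$ have trivial determinant.

By \eqref{selfdual}, the set of eigenvalues of any element in the image of $\rho_i'$ is stable under $z\mapsto\sigma(z)^{-1}$. On $p$-th roots of unity, for $p\in P$, this map is $z\mapsto z^\ell$. Lemma \ref{torsionlem} shows that the image of $\rho_i'$ has order prime to $P$. So $\rho_i'\circ\mathrm{sp}$ factors through $\Pi$, and we denote the resulting representation again by $\rho_i'$.

Tensor products and duals of companions are companions, so we may apply Lemma \ref{dimlem} to them. It shows first that the $\tau'$, for $\tau\in\mathcal T$, are irreducible and pairwise non-isomorphic as representations of $\Delta$. It shows next that the multiplicity of $\tau'$ in $(\rho_i')^{\otimes b}$ equals that of $\tau$ in $\rho_i^{\otimes b}$. Comparing dimensions, every irreducible constituent of $(\rho_i')^{\otimes b}$ is one of the $\tau'$, and (1) follows from \eqref{selfdual}. For (2), apply Lemma \ref{dimlem} to $\rho_i^\vee\otimes\rho_j$ and the image in $\Delta$ of the preimage of $U$ in $\pi_1(X)$. Finally, (3) follows from Lemma \ref{dimlem} and \eqref{h1}.
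\end{proof}

We can now prove Theorem \ref{rigidintro}.

\begin{thm}\label{rigidthm}
Let $\Gamma$ be a finitely generated group and let $n\geq 2$. There is a number field $L$, depending only on $\Gamma$ and $n$, with the following property. Let $p\geq n+2$ be a prime unramified in $L$, and suppose that $\Gamma^{(p')}\cong\pi_1(X)^{(p')}$ for a smooth proper variety $X$ over an algebraically closed field of characteristic $p$ or $0$. Then every irreducible, cohomologically rigid $\rho\colon\Gamma\to\SL_n(\CC)$ preserves a non-degenerate Hermitian form. If the complex Zariski closure of $\rho(\Gamma)$ is connected, then its real Zariski closure is of Hodge type.
\end{thm}

\begin{proof}
Let $R$ be the set of isomorphism classes of irreducible, cohomologically rigid representations $\Gamma\to\SL_n(\Qb)$. The conjugacy class of such a representation is open in the variety $\Hom(\Gamma,\SL_n)$, by \cite{weil}. So $R$ is finite, and it does not change when $\Qb$ is replaced by an algebraically closed extension.

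If $r\in R$ has connected Zariski closure $G_r$, then $G_r$ is semisimple, and each of its irreducible representations occurs in some tensor power of $r$. Choose $a\geq 1$ such that, for every such $r$, the highest weights of the constituents of the $r^{\otimes b}$ with $1\leq b\leq a$ span the rational weight space of $G_r$. Let $L$ be a finite Galois extension of $\QQ$ over which all irreducible constituents of all $r^{\otimes b}$, for $r\in R$ and $1\leq b\leq a$, can be realized.

Let $p$ and $X$ be as in the statement. Put $P=\{p\}$, and identify $\Pi$ with $\Gamma^{(p')}$. For any prime $\ell'\neq p$ and any $\ell'$-adic representation $V$ of $\Pi$, restriction gives an isomorphism
\begin{equation}\label{discrete}
H^1(\Pi,V)\cong H^1(\Gamma,V).
\end{equation}
It is injective because $\Gamma$ is dense in $\Pi$. For surjectivity, $\Gamma$ is finitely generated and preserves a lattice in $V$, so a cocycle on $\Gamma$ is bounded. The closure of the image of $\Gamma$ in $V\rtimes\GL(V)$ is then compact of order prime to $p$, and the cocycle extends to $\Pi$.

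Since $p$ is unramified in $L$, we have $L\cap\QQ(\mu_p)=\QQ$. So there are infinitely many primes $\ell$ that split completely in $L$ and are primitive roots modulo $p$. They are $n$-admissible, as $p-1>n$. Realize each $r\in R$ over $L$, and take such an $\ell$, large enough that an embedding $\iota\colon\Qb\to\Qb_\ell$ carries each $r(\Gamma)$ into $\SL_n(\ZZ_\ell)$. By Lemma \ref{torsionlem}, $\iota r$ extends to a representation $\rho_r$ of $\Pi$. By \eqref{discrete}, the set $\cR$ in case (b) of Proposition \ref{keyprop} consists exactly of the $\rho_r$. In particular it is finite.

Apply the proposition to all the $\rho_r$. By (3) and \eqref{discrete}, the restriction of $\rho_r'$ to $\Gamma$ is $\iota'r'$ for some $r'\in R$. By (2), the map $r\mapsto r'$ is injective, so it is a permutation of $R$. If $\tau$ is an irreducible constituent of $(r')^{\otimes b}$ with $1\leq b\leq a$, then $\sigma\iota'\tau\cong\iota'\ol\tau$, because $\tau$ can be realized over $L$. Thus (1) gives $\ol\tau\cong\tau^\vee$. As $r'$ runs over all of $R$, this holds for the constituents of $\rho^{\otimes b}$ for our given $\rho$.

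Taking $b=1$, we find that $\rho$ preserves a non-degenerate sesquilinear form. By Schur's lemma a multiple $h$ of this form is Hermitian. The real Zariski closure $H$ of $\rho(\Gamma)$ then lies in the real form $\SU(h)$ of $\SL_n$, so $H_\CC$ is the complex Zariski closure. If the latter is connected, then $H$ is of Hodge type by Lemma \ref{hodgelem} and the choice of $a$.
\end{proof}

\begin{cor}\label{examples}
Let $\Gamma$ be one of the following:
\begin{enumerate}
\item a cocompact lattice in $\Spin(2m+1,1)$ with $m\geq 1$, for example the fundamental group of a closed orientable hyperbolic $3$-manifold;
\item the group of automorphisms of determinant $1$ of a free group of rank $n\geq 3$.
\end{enumerate}
Then for all but finitely many $p$, there is no smooth proper variety $X$ in characteristic $p$ with $\pi_1(X)^{(p')}\cong\Gamma^{(p')}$.
\end{cor}

\begin{proof}
In each case we exhibit an irreducible, cohomologically rigid representation with trivial determinant that preserves no non-degenerate Hermitian form.

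(1) Take a half-spin representation $S^+$. It is irreducible on $\Gamma$ by the Borel density theorem. The representation $\ad S^+$ is a sum of non-trivial constituents of even exterior powers of the standard representation. None of their highest weights is a multiple of the highest weight of the standard representation, so $H^1(\Gamma,\ad S^+)=0$ by Raghunathan's vanishing theorem (\cite{raghunathan}). The Cartan involution is induced by a reflection, so Lemma \ref{hodgelem} gives $(\ol{S^+})^\vee\cong S^-$. This is not isomorphic to $S^+$ on $\Gamma$, again by density. For the example, recall that the holonomy of an orientable hyperbolic $3$-manifold lifts to $\SL_2(\CC)=\Spin(3,1)$.

(2) Take the standard representation $V$ of the quotient $\SL_n(\ZZ)$. It is real and not self-dual. The kernel of $\Gamma\to\SL_n(\ZZ)$ has first homology $V^\vee\otimes\wedge^2V$ with complex coefficients (see \cite{kawazumi}). There is no non-zero equivariant map from this to $\ad V$, since $\SL_n(\ZZ)$ is Zariski-dense in $\SL_n$ and the central characters differ. Also $H^1(\SL_n(\ZZ),\ad V)=0$, by Theorem \ref{margulis} below. The inflation-restriction sequence gives $H^1(\Gamma,\ad V)=0$.
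\end{proof}

\section{The case of higher rank lattices}\label{latticesec}

In this section $G$ is an absolutely almost simple, simply connected group over a number field $F$. We put $\bG=\Res_{F/\QQ}G$ and assume that $\bG_\RR$ has real rank at least $2$. We let $\Gamma\subset\bG(\QQ)$ be an arithmetic subgroup. By the Borel density theorem, $\Gamma$ and its finite-index subgroups are Zariski-dense in $\bG$.

\subsection{The obstruction}
We use superrigidity in the following form.

\begin{thm}[{\cite[Chapter VIII, Theorem B]{margulis}}]\label{margulis}
Every finite-dimensional representation of $\Gamma$ over an algebraically closed field of characteristic zero agrees, on a subgroup of finite index, with an algebraic representation of $\bG$.
\end{thm}

It follows that all such representations are semisimple, so that $H^1(\Gamma,V)=0$ for all of them. By \cite{weil}, $\Gamma$ therefore has only finitely many irreducible representations in each dimension.

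Let $L$ be the finite Galois extension of $\QQ$ cut out by the action of $\Gal(\Qb/\QQ)$ on the Dynkin diagram of $\bG$. Let $R_n$ be the finite set of isomorphism classes of irreducible $n$-dimensional representations of $\bG_{\Qb}$. The group $\Gal(\Qb/\QQ)$ acts on $R_n$ through $\Gal(L/\QQ)$. If $\bG$ splits over $\QQ_\ell$, then $\ell$ splits completely in $L$, and for every $\iota\colon\Qb\to\Qb_\ell$ and $r\in R_n$ the representation $\iota r$ is defined over $\QQ_\ell$.

\begin{thm}\label{latticethm}
Let $X$, $P$ and $\Pi$ be as in Assumption \ref{setup}. Let $\ell$ be an $n$-admissible prime such that $\bG$ splits over $\QQ_\ell$, and fix $\iota\colon\Qb\to\Qb_\ell$. Suppose that there is a homomorphism $\varphi\colon\Gamma\to\Pi$ with dense image such that, for each $r\in R_n$, we have $\iota r|_\Gamma=\rho_r\circ\varphi$ for some representation $\rho_r\colon\Pi\to\SL_n(\QQ_\ell)$. Then $\ol r\cong r^\vee$ for all $r\in R_n$.
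\end{thm}

\begin{proof}
The set $\cR$ in case (a) of Proposition \ref{keyprop} is finite, since it injects into the set of irreducible $n$-dimensional representations of $\Gamma$. It contains the $\rho_r$. Apply the proposition to them with $a=1$.

By Theorem \ref{margulis}, there is a finite-index subgroup $\Gamma_1\subset\Gamma$ such that, for each $r\in R_n$, the representation $\rho_r'\circ\varphi$ is isomorphic on $\Gamma_1$ to $\iota'r'$ for an $n$-dimensional algebraic representation $r'$ of $\bG_{\Qb}$. The closure $U$ of $\varphi(\Gamma_1)$ is open in $\Pi$. By Zariski density of $\Gamma_1$ and part (2) of the proposition,
\[
\dim\Hom_{\bG}(r',s')=\dim\Hom_U(\rho_r',\rho_s')=\dim\Hom_U(\rho_r,\rho_s)=\dim\Hom_{\bG}(r,s)
\]
for all $r,s\in R_n$. So each $r'$ is irreducible, and $r\mapsto r'$ is a permutation of $R_n$.

Since $\Gamma_1\subset\bG(\QQ)$ and $\sigma\iota'=\iota'c$ on $L$, we have $\sigma\iota'r'\cong\iota'\ol{r'}$ on $\Gamma_1$. Part (1) of the proposition and Zariski density now give $\ol{r'}\cong(r')^\vee$. As $r'$ runs over all of $R_n$, the theorem follows.
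\end{proof}

\begin{cor}\label{latticecor}
Suppose that $\bG_\RR$ is not of Hodge type. Let $n$ be the least dimension of an irreducible representation $r$ of $\bG_\CC$ with $\ol r\not\cong r^\vee$.
\begin{enumerate}
\item Let $p\geq n+2$ be a prime unramified in $L$. Let $X$ be a smooth variety over $\Fpb$, or a smooth variety with a good compactification over an algebraically closed field of characteristic $p$ or $0$. Then $\pi_1(X)^{(p')}\not\cong\Gamma^{(p')}$.
\item Let $p$ be any prime and let $S$ be a finite set of primes. Then the closure of $\Gamma$ in $\prod_{\ell\notin S}\bG(\QQ_\ell)$ is not the fundamental group of a smooth variety over $\Fpb$.
\end{enumerate}
\end{cor}

\begin{proof}
A representation $r$ as in the statement exists by Lemma \ref{hodgelem}. In both parts we assume that an isomorphism exists and contradict Theorem \ref{latticethm}, taking for $\varphi$ the natural map. The group $\bG$ is quasi-split at almost all primes, so it splits over $\QQ_\ell$ for almost all $\ell$ that split completely in $L$.

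For (1), take $P=\{p\}$. As $L\cap\QQ(\mu_p)=\QQ$, we can choose such an $\ell$ that is a primitive root modulo $p$, and hence $n$-admissible. For $r\in R_n$, the closure of $\iota r(\Gamma)$ in $\SL_n(\QQ_\ell)$ is compact. It has order prime to $p$ by Lemma \ref{torsionlem}, so $\iota r|_\Gamma$ extends to $\Gamma^{(p')}$.

For (2), take $P=\emptyset$ and any such $\ell\notin S\cup\{p\}$. Then $\iota r|_\Gamma$ extends to the closure of $\Gamma$ by projection to $\bG(\QQ_\ell)$.
\end{proof}

For $G=\SL_n$ over $\QQ$ with $n\geq 3$, we have $L=\QQ$, and the integer of Corollary \ref{latticecor} is $n$. This proves Theorem \ref{slnintro}.

\begin{rmk}\label{sharp}
Let $n\geq 3$ and $p\leq n+1$. By the congruence subgroup property (\cite{bms}), the finite simple quotients of $\SL_n(\ZZ)$ are the groups $\PSL_n(\FF_\ell)$. Each has order divisible by $p$. This is clear if $\ell=p$. If $\ell\equiv 1\pmod p$, use the matrix $\mathrm{diag}(\zeta,\zeta^{-1},1,\dots,1)$ with $\zeta$ of order $p$. Otherwise $p$ divides $\ell^d-1$ for some $d$ with $2\leq d\leq p-1\leq n$, and does not divide $\ell-1$. Hence $\SL_n(\ZZ)^{(p')}$ is trivial, and so it is the fundamental group of $\mathbb P^1$.
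\end{rmk}

\subsection{Construction of Hermitian inner forms}
If $\bG_\RR$ is of Hodge type, then $F$ is totally real and $G_{F_v}$ is of Hodge type for each real place $v$. The symmetric space of $\bG_\RR$ need not be Hermitian, but we can often make it so without changing $G$ at any finite place.

\begin{prop}\label{innerform}
Suppose that $\bG_\RR$ is of Hodge type, that $F\neq\QQ$, and that $G$ is not of type $G_2$, $F_4$ or $E_8$. Then $G$ has an inner form $G'$ such that:
\begin{enumerate}
\item $G'(\A_{F,f})\cong G(\A_{F,f})$ as topological groups;
\item for each real place $v$, the group $G'(F_v)$ is compact or has Hermitian symmetric space;
\item $G'(F_v)$ is non-compact for at least one real place $v$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M$ be the quotient of the coweight lattice of $G$ by the coroot lattice. It is a finite $\Gal(\Qb/F)$-module, and it is non-zero by our assumption on the type. Kottwitz defines, for each place $v$, a map $\kappa_v$ from $H^1(F_v,G^{\mathrm{ad}})$ to the coinvariants of $M$ under a decomposition group at $v$. A family of local classes $(\xi_v)$, almost all trivial, comes from $H^1(F,G^{\mathrm{ad}})$ if and only if $\sum_v\kappa_v(\xi_v)=0$ in $M_{\Gal(\Qb/F)}$ (\cite[Theorem 1.2 and Proposition 2.6]{kottwitz}). We take $\xi_v$ to be trivial for every finite $v$.

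Let $v$ be real, and choose a compact maximal torus $T$ of $G^{\mathrm{ad}}_{F_v}$. Complex conjugation acts by $-1$ on $X_\bullet(T)$, and hence on $M$. There is a Cartan involution fixing $T$ pointwise, and it has the form $\inn(\nu_v(-1))$ for some $\nu_v\in X_\bullet(T)$. For $\nu\in X_\bullet(T)$, consider the cocycle that sends complex conjugation to $\nu(-1)$. Its Kottwitz invariant is the class of $\nu$ in $M/2M$, and the corresponding twist of $G_{F_v}$ has Cartan involution $\inn((\nu_v+\nu)(-1))$.

Every class in $M$ contains a coweight that is zero or minuscule. Let $\mu_v$ be such a coweight in the class of $\nu_v$, and let $\xi_v$ be the cohomology class attached to $\nu=\mu_v-\nu_v$. Then $\kappa_v(\xi_v)=0$. The twisted group has Cartan involution $\inn(\mu_v(-1))$, so it is compact if $\mu_v=0$, and non-compact of Hermitian type otherwise.

It may happen that $\mu_v=0$ for every real $v$. In that case choose a non-zero $m\in M$ and two distinct real places. At these two places, replace $\mu_v$ by a minuscule coweight in the class $m$, and redefine $\xi_v$ accordingly. The sum of the invariants is now the image of $2m$ in $M_{\Gal(\Qb/F)}$. This is zero, because complex conjugation acts on $M$ by $-1$.

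In either case $(\xi_v)$ comes from a global class, and the corresponding inner form $G'$ satisfies (2) and (3). It is isomorphic to $G$ over $F_v$ for every finite $v$. By Lang's theorem, almost all of these isomorphisms can be chosen to respect integral models, which gives (1).
\end{proof}

\subsection{The classification}
We need the following known cases of the congruence subgroup property, due to Kneser, Raghunathan, Rapinchuk and Tomanov (see \cite[\S 9.5]{pr}). An absolutely almost simple, simply connected group over a number field has finite congruence kernel if it is of type $B_m$ or $C_m$ ($m\geq 2$), $D_m$ ($m\geq 5$) or $E_7$, and has rank at least $2$ at some archimedean place.

\begin{thm}\label{classification}
The implications and equivalences stated in Theorem \ref{classintro} hold.
\end{thm}

\begin{proof}
Assume (2), and let $X$ be the complex variety in question. Choose a good compactification of $X$, and spread it out over a finitely generated subring of $\CC$. This ring has a closed point of characteristic $p$ for all but finitely many $p$. The geometric fiber at such a point has the same prime-to-$p$ fundamental group as $X$ (\cite[Expos\'e XIII]{sga1}), which gives (3). The implication $(3)\Rightarrow(4)$ is trivial. The implication $(4)\Rightarrow(1)$ follows from Corollary \ref{latticecor}(1), since the condition on $p$ there depends only on $\bG$ and not on the arithmetic subgroup.

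It remains to prove $(1)\Rightarrow(2)$ in the two listed cases. The real forms of type $A_m$ that are of Hodge type are the groups $\SU(a,b)$. So in type $A_m$ the symmetric space $D$ of $\bG_\RR$ is Hermitian. For a torsion-free subgroup $\Gamma_1\subset\Gamma$ of finite index, $\Gamma_1\backslash D$ is a smooth quasi-projective variety by the Baily--Borel theorem, and its topological fundamental group is $\Gamma_1$.

In the second case, let $G'$ be given by Proposition \ref{innerform}, and let $\Gamma'\subset G'(F)$ be an arithmetic subgroup. The non-compact Hermitian real forms of the listed types have real rank at least $2$, so $G'$ has finite congruence kernel. The group $G$ has finite congruence kernel by hypothesis. Together with strong approximation, this shows that $\widehat\Gamma$ and $\widehat{\Gamma'}$ have open subgroups that map isomorphically onto compact open subgroups of $G(\A_{F,f})\cong G'(\A_{F,f})$. Any two compact open subgroups are commensurable. So there are finite-index subgroups $\Gamma_1\subset\Gamma$ and $\Gamma_1'\subset\Gamma'$ with isomorphic profinite completions, and we may take $\Gamma_1'$ to be torsion-free. If $D'$ is the Hermitian symmetric space of $G'(F\otimes\RR)$, then $\Gamma_1'\backslash D'$ is a smooth quasi-projective variety with \'etale fundamental group $\widehat{\Gamma}_1$.
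\end{proof}

\begin{rmk}\label{limits}
We close by listing what these arguments do not give.
\begin{enumerate}
\item The implication $(1)\Rightarrow(2)$ of Theorem \ref{classintro} is not proved in general. For types $D_4$ and $E_6$ with $F\neq\QQ$, our proof applies whenever $G$ and $G'$ have finite congruence kernel. For $F=\QQ$, the inner form produced in the proof of Proposition \ref{innerform} may be compact at the real place. For types $G_2$, $F_4$ and $E_8$ there are no Hermitian forms, and we have no construction.
\item Theorem \ref{rigidthm} assumes cohomological rigidity, whereas Simpson's theorem needs only that the representation be isolated. It also assumes that $X$ is proper. Both hypotheses serve to show that the companions are again rigid. For higher rank lattices this is automatic, which is why Theorem \ref{latticethm} applies to all smooth varieties over $\Fpb$.
\end{enumerate}
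\end{rmk}

\end{document}
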